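\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\ve}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Prescribing the small eigenvalues of hyperbolic surfaces]
{Prescribing the small eigenvalues of hyperbolic surfaces using connected sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite nondecreasing sequence in the interval $(0,1/4)$ is the beginning of the nonzero Laplace spectrum of a closed hyperbolic surface. The values and the multiplicities are attained exactly, the genus can be any sufficiently large integer, and the next eigenvalue can be made to exceed any given number less than $1/4$. The same holds for hyperbolic orbisurfaces with any given list of cone points. The constant $1/4$ cannot be increased. This extends a construction of Colin de Verdi\`ere, which in curvature $-1$ prescribes the eigenvalues only up to a small common factor. Our surfaces are connected sums of a large random cover of the thrice-punctured sphere with pieces of bounded size, each carrying one eigenvalue. Multiple eigenvalues arise from balancing two interactions of opposite sign between these pieces, one through thin necks and the other through the large summand.
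\end{abstract}

\maketitle

\tableofcontents


\section{Introduction}
\label{sec:intro}

Removing a small ball from a Riemannian manifold, or replacing the ball with a small copy of another manifold, has little effect on a bounded part of the Laplace spectrum. Results of this kind go back to Rauch and Taylor \cite{rauchtaylor}. They were proved for connected sums by Takahashi \cite{takahashi}, and for connected sums of orbifolds by Farsi, Proctor, and Seaton \cite{FPS}. Colin de Verdi\`ere found that such an approximation becomes an exact statement when it is applied to a family of models with enough parameters to absorb the error \cite{CdV86,CdV87,CdV88}. He proved in this way that any finite nondecreasing sequence of positive numbers is the beginning of the nonzero spectrum of some metric on a given closed manifold of dimension at least $3$. The same strategy gives the corresponding theorem for orbifolds in \cite{FPS}.

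In this paper, we ask how much of this freedom remains when the metric is required to be hyperbolic: which finite sequences are the first nonzero eigenvalues of a closed surface of curvature $-1$? This is a basic case of Sarnak's program of prescribing the spectra of locally uniform geometries \cite{sarnak}. The natural range for the question is $(0,1/4)$, because for each $k$, the upper limit of the $k$th eigenvalue as the genus tends to infinity is at most $1/4$ \cite{cheng}.

Two kinds of answers are known. The first concerns eigenvalues near $0$. Pinching the closed geodesics of a surface modeled on a complete graph realizes the sequence $ta_1,\ldots,ta_N$ for small $t>0$, where the $a_k$ are arbitrary; see Colin de Verdi\`ere \cite{CdV87} and Colbois and Colin de Verdi\`ere \cite{CCdV}. The corresponding problem for graphs is studied in genus $3$ in the recent paper \cite{EJT}. These methods do not reach eigenvalues of a given size. The second kind concerns the first eigenvalue $\lambda_1$ alone. Hide and Magee proved that $\lambda_1$ can tend to $1/4$ as the genus grows \cite{HM}. Anantharaman and Monk proved that this is the typical behavior in large genus \cite{AM}, so by continuity every number in $(0,1/4)$ occurs as $\lambda_1$ in every large genus. Magee showed that the first eigenvalues of arithmetic surfaces are dense in $[0,1/4]$ \cite{magee}, and Hide and Petri treated closed arithmetic surfaces; see \cite{petri} for a survey of this area. Symmetry produces multiple eigenvalues away from $0$, as in \cite{FGPP}, but it does not allow one to choose their values. For regular graphs, the joint limit points of the top eigenvalues have been determined through the work of Alon and Wei \cite{alonwei} and of Dong and McKenzie \cite{dongmckenzie}. Those results are approximate, and so say nothing about multiplicities.

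Here, we answer the question on the whole interval $(0,1/4)$. Given any real numbers
\[
    0<a_1\leq a_2\leq\cdots\leq a_N<b<1/4,
\]
we show in Theorem~\ref{thrm:Main} that in every sufficiently large genus there is a closed hyperbolic surface $S$ with
\[
    \lambda_k(S)=a_k\quad(1\leq k\leq N)
    \qquad\text{and}\qquad
    \lambda_{N+1}(S)>b.
\]
We may also require $S$ to have any given list of cone points. To our knowledge, it was not previously known even that every number in $(0,1/4)$ occurs as a first eigenvalue of any given multiplicity. Theorem~\ref{thrm:Sharp} shows that $1/4$ cannot be replaced by a larger constant, and Theorem~\ref{thrm:Limit} determines the limit points of $(\lambda_1,\ldots,\lambda_N)$ in large genus. We do not treat the endpoint $1/4$ itself, and we give no explicit bound on the genus.

The proof follows the pattern of \cite{CdV87,FPS}: we form connected sums with small summands, approximate the spectrum, and remove the error using a family of models. A hyperbolic summand cannot be rescaled, so we make it small by letting the other summand grow. The large summand is a random cover of the thrice-punctured sphere, which has no spectrum in $(0,b]$ by \cite{HM}. We attach to it $N$ summands with cores of bounded area, and the $i$th of these keeps one eigenvalue near $a_i$. Planting localized eigenfunctions in a space with a nearly optimal gap is a familiar device for graphs \cite{alonwei}. Our gluing uses the ideas of Brooks on large cusps \cite{brooks} and of Buser, Burger, and Dodziuk on joining cusps in pairs \cite{BBD}.

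The main difficulty lies in the multiplicities. Summands with the same eigenvalue interact, and the interaction splits that eigenvalue. We describe this by an interaction matrix in the manner of Helffer and Sj\"ostrand \cite{HS}. Joining two summands by a thin neck changes one off-diagonal entry by an adjustable amount, but always in the negative direction. The new point is that the large summand can be made to contribute a positive amount of the same order. We attach the small summands along cusps whose widths are comparable to the total area. A law of large numbers then expresses their interaction in terms of the scattering coefficient of the thrice-punctured sphere, and the sign of this coefficient is determined by the fact that $\zeta<0$ on $(0,1)$; see Theorem~\ref{thrm:Cover}. The two contributions can therefore be made to cancel exactly.

The paper is organized as follows. Sections~\ref{sec:Prelim} and \ref{sec:Quad} contain background on the ends of hyperbolic surfaces and on quadratic forms, and may be consulted as needed. We construct the small summands in Section~\ref{sec:Small} and the large summand in Section~\ref{sec:Cover}. In Section~\ref{sec:Sums}, we form the connected sums and compute their interaction matrices. Section~\ref{sec:Prescribe} contains the main theorem and its consequences.


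\section{Hyperbolic surfaces and their ends}
\label{sec:Prelim}

In this section, we fix our conventions and describe the rotationally symmetric regions along which the gluing will take place. General references are \cite{borthwick,buser}.

\subsection{Conventions}

An \emph{orbisurface} is an oriented two-dimensional orbifold, so its singular points are cone points. A surface is an orbisurface with no cone points. A metric is \emph{hyperbolic} if it is complete and has curvature $-1$. We take the Laplacian $\Delta$ to be non-negative, write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2$, and set $\|u\|_{H^1}^2=\|\nabla u\|^2+\|u\|^2$. If $X$ is closed and connected, its eigenvalues are $0=\lambda_0<\lambda_1\leq\cdots$, repeated according to multiplicity. For any complete $X$, we let $\mu(X)$ be the bottom of the spectrum and $\NN(X,t)$ the rank of the spectral projection for $[0,t]$.

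A hyperbolic surface with finitely generated fundamental group has no essential spectrum below $1/4$; see \cite{borthwick}. We will use the following bound when $\chi(X)=-1$.

\begin{theorem}[{\cite{OR,BMM}}]
\label{thrm:OR}
Let $X$ be a connected hyperbolic surface with finitely generated fundamental group and $\chi(X)<0$. Then $\NN(X,t)\leq-\chi(X)$ for every $t<1/4$.
\end{theorem}

Two metrics $h$ and $h'$ are \emph{$\eta$-close} on a set if $(1+\eta)^{-1}h\leq h'\leq(1+\eta)h$ there. For $\eta\leq1$, passing from one to the other changes $\langle u,v\rangle$ by $O(\eta)\|u\|\|v\|$ and $\langle\nabla u,\nabla v\rangle$ by $O(\eta)\|\nabla u\|\|\nabla v\|$.

\begin{lemma}
\label{lem:Uniformize}
Let $h$ be a metric on a closed connected orbisurface whose curvature $K$ satisfies $|K+1|\leq\eta\leq1/2$. Then there is a unique hyperbolic metric conformal to $h$. It is $2\eta$-close to $h$ and depends continuously on $h$ in the $\mathcal{C}^\infty$ topology.
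\end{lemma}
\begin{proof}
The Euler characteristic is negative, so the uniformization theorem gives a unique hyperbolic metric $e^{2u}h$. We have $\Delta u+K+e^{2u}=0$. Evaluating at a maximum and at a minimum of $u$ gives $1-\eta\leq e^{2u}\leq1+\eta$. The linearization $\Delta+2e^{2u}$ is invertible, which gives the continuity.
\end{proof}

\subsection{Cusps, funnels, and cones}

For $\kappa\in\R$, the metric
\begin{equation}
\label{eq:End}
    h_\kappa=dr^2+(e^r+\kappa e^{-r})^2\,d\theta^2,\qquad\theta\in\R/\Z,
\end{equation}
has curvature $-1$. There are three cases.
\begin{enumerate}
\item   If $\kappa=0$ and $r\in\R$, we obtain the parabolic cylinder $Z$, with its cusp at $r=-\infty$. The cusps of any hyperbolic surface have disjoint neighborhoods isometric to $\{r\leq0\}$.
\item   If $\kappa=\ell^2/4$ and $r\geq\log(\ell/2)$, we obtain a funnel bounded by a geodesic of length $\ell$. Two such funnels form the hyperbolic cylinder $C_\ell$, with metric $d\rho^2+\ell^2\cosh^2\!\rho\,d\theta^2$ and $r=|\rho|+\log(\ell/2)$.
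\item   If $\kappa=-\pi^2/q^2$ and $r\geq\log(\pi/q)$, we obtain the cone $D_q=\HH/\Z_q$, where $\HH$ is the hyperbolic plane.
\end{enumerate}
Each of $Z$, $C_\ell$, and $D_q$ has $\mu=1/4$.

Let $1/2<s<1$. For functions of $r$ alone, the equation $\Delta u=s(1-s)u$ has a regular singular point at $r=\infty$. It has the two solutions
\begin{equation}
\label{eq:Radial}
    u_p(r)=e^{-pr}\big(1+O(\kappa e^{-2r})\big),\qquad p\in\{s,1-s\},
\end{equation}
in which the last factor is a power series in $\kappa e^{-2r}$. This estimate may be differentiated, and it is uniform when $|\kappa|e^{-2r}\leq1/2$ and $s$ stays in a compact subinterval. Near $r=\infty$, the function $u_s$ is in $H^1$ and $u_{1-s}$ is not in $L^2$.

\begin{lemma}
\label{lem:Neck}
For $1/2<s<1$ there are constants $T>0$ and $T'\in\R$ with the following property. For every $\ell>0$, the equation $\Delta\Psi=s(1-s)\Psi$ on $C_\ell$ has a solution, depending only on $\rho$, such that
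\[
    \Psi=u_{1-s}+T'\ell^{2s-1}u_s\quad\text{for }\rho<0,
    \qquad
    \Psi=T\ell^{2s-1}u_s\quad\text{for }\rho>0.
\]
\end{lemma}
\begin{proof}
In the coordinate $\rho$ the equation does not involve $\ell$, and $u_p=(\ell/2)^{-p}V_p(|\rho|)$ with $V_p$ independent of $\ell$. Let $V$ be the solution on $\R$ that equals $V_s$ for $\rho>0$, and write $V(-\rho)=cV_{1-s}(\rho)+c'V_s(\rho)$ for $\rho>0$. If $V(\rho_0)=0$, then the function equal to $V$ on $\{\rho>\rho_0\}$ and to $0$ elsewhere lies in $H^1(C_\ell)$ and has Rayleigh quotient $s(1-s)<1/4$, which is impossible. Hence $V>0$ and $c\geq0$. Moreover $c\neq0$, since otherwise $V\in H^1(C_\ell)$. We take $\Psi=c^{-1}(\ell/2)^{s-1}V$.
\end{proof}

For a function $\beta$ of $r$, the commutator $[\Delta,\beta]$ will always be formed with the metric $h_0$, so that
\[
    [\Delta,\beta]u=-2\beta'\partial_ru-(\beta''+\beta')u.
\]
Using $h_\kappa$ instead would change it by $O(\kappa e^{-2r})|\beta'u|$. If $\beta$ equals $1$ near $r_1$ and $0$ near $r_2>r_1$, then an integration by parts gives
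\begin{equation}
\label{eq:Wronskian}
    \int_{r_1}^{r_2}\big([\Delta,\beta]e^{-sr}\big)\,e^{(s-1)r}\,e^r\,dr=-(2s-1).
\end{equation}


\section{Quadratic forms}
\label{sec:Quad}

We now record two general lemmas. The first bounds the number of small eigenvalues of a glued surface, and the second reduces the study of a cluster of eigenvalues to a finite matrix.

\begin{lemma}
\label{lem:Localize}
For $0\leq t<t'\leq1/4$ there is an $\eta>0$ with the following property. Let $X$ be a complete orbisurface, and let $\chi_1,\ldots,\chi_k$ be Lipschitz functions on $X$ with $\sum\chi_j^2=1$ and $\sum|\nabla\chi_j|^2\leq\eta$. Suppose that a neighborhood of the support of each $\chi_j$ is identified with an open subset of a complete orbisurface $X_j$, on which the two metrics are $\eta$-close. Then $\NN(X,t)\leq\sum_j\NN(X_j,t')$.
\end{lemma}
\begin{proof}
Otherwise there is a $u\neq0$ in the spectral subspace of $X$ for $[0,t]$ such that each $\chi_ju$ is orthogonal to the spectral subspace of $X_j$ for $[0,t']$. The localization formula (see \cite{simon}) then gives
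\[
    t\|u\|^2\geq\|\nabla u\|^2
    =\sum_j\|\nabla(\chi_ju)\|^2-\int_X\sum_j|\nabla\chi_j|^2u^2
    \geq\big(t'-O(\eta)\big)\|u\|^2,
\]
which is false for small $\eta$.
\end{proof}

Let $S$ be a closed orbisurface and let $0<a<1$. For $u,v\in H^1(S)$, we set
\begin{equation}
\label{eq:Q}
    Q(u,v)=\langle\nabla u,\nabla v\rangle-a\langle u,v\rangle,
    \qquad
    \|u\|_*=\sup_{\|v\|_{H^1}=1}|Q(u,v)|.
\end{equation}

\begin{lemma}
\label{lem:Project}
Let $\Pi$ be the spectral projection of $S$ for $(a-\delta,a+\delta)$. There is a constant $C$, depending only on $\delta$, such that for all $u,v\in H^1(S)$,
\[
    \|u-\Pi u\|_{H^1}\leq C\|u\|_*
    \quad\text{and}\quad
    |Q(\Pi u,\Pi v)-Q(u,v)|\leq C\|u\|_*\|v\|_*.
\]
\end{lemma}
\begin{proof}
If $u$ has coefficients $\hat u_k$ in an orthonormal basis of eigenfunctions, then
\[
    \|u\|_{H^1}^2=\sum_k(1+\lambda_k)\hat u_k^2
    \quad\text{and}\quad
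    \|u\|_*^2=\sum_k\frac{(\lambda_k-a)^2}{1+\lambda_k}\hat u_k^2.
\]
When $|\lambda_k-a|\geq\delta$, we have $1+\lambda_k\leq(1+2/\delta)|\lambda_k-a|$, and the first inequality follows. The second follows from the first and the identity $Q(u,v)-Q(\Pi u,\Pi v)=Q(u-\Pi u,v-\Pi v)$.
\end{proof}


\section{Summands with one small eigenvalue}
\label{sec:Small}

In this section, we construct the small summands. Each has a funnel, along which it will be attached to the large summand, and a number of cusps, along which it will be joined to other small summands.

By a \emph{continuous family} $(P_\tau)_{\tau\in[0,1]}$ of hyperbolic surfaces with one funnel and $k$ cusps, we mean a path in Teichm\"uller space, with the length of the funnel's geodesic allowed to vary. We represent it by metrics on a fixed surface that vary continuously in $\mathcal{C}^\infty$ on compact sets, equal $h_0$ on a fixed neighborhood $\{r\leq0\}$ of each cusp, and equal $h_{\kappa(\tau)}$ on a fixed neighborhood $\{r\geq r_0\}$ of the remaining end. Nearby metrics in the family are then uniformly close, so $\mu(P_\tau)$ is continuous in $\tau$.

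\begin{proposition}
\label{prop:Small}
Let $0<a<b'<1/4$ and $k\geq0$. There is a continuous family $(P_\tau)$ of hyperbolic surfaces of genus one, with one funnel and $k$ cusps, such that $\NN(P_\tau,b')\leq1$ for all $\tau$ and $\mu(P_0)<a<\mu(P_1)$.
\end{proposition}
\begin{proof}
We begin with $k=0$. Consider a hyperbolic torus with one funnel, bounded by a geodesic of length $\ell$. The function that equals $1$ on the convex core, which has area $2\pi$, and decreases linearly to $0$ over the first unit of the funnel has Rayleigh quotient at most $\ell$. Let $W_0$ be such a torus with $\ell<a$. Next, a Schottky group that pairs four sufficiently small half-planes crosswise has exponent of convergence less than $1/2$. Its quotient $W_1$ is a torus with one funnel, and $\mu(W_1)=1/4$; see \cite{patterson,borthwick}. Join $W_0$ to $W_1$ by a continuous family $W_\tau$. By Theorem~\ref{thrm:OR}, we have $\NN(W_\tau,t)\leq1$ for all $t<1/4$.

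Now let $k\geq1$, and let $d$ be large. Choose $k$ half-planes in the funnel of $W_\tau$, depending continuously on $\tau$. We take them so small that their $d$-neighborhoods are embedded and pairwise disjoint, and that for $\tau=0$ they miss the support of the function above. Choose one half-plane with embedded $d$-neighborhood in each of $k$ copies of $Z$. Delete all of these half-planes, and glue each copy of $Z$ to $W_\tau$ along the resulting geodesics, continuously in $\tau$. This produces a hyperbolic surface $P_\tau$ with one funnel and $k$ cusps. The test function shows that $\mu(P_0)<a$.

The $d$-neighborhood of each seam is isometric to the $d$-neighborhood of a geodesic in $\HH$. Hence each piece of $P_\tau$, enlarged by the $d$-neighborhoods of its seams, embeds isometrically in $W_\tau$ or in $Z$. Functions of the signed distance to the seams give a partition as in Lemma~\ref{lem:Localize} with gradients $O(1/d)$. Fix $b''\in(b',1/4)$. Since $\NN(Z,b'')=0$, for large $d$ we obtain $\NN(P_\tau,b')\leq\NN(W_\tau,b'')$. The right side is at most $1$, and it is $0$ when $\tau=1$.
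\end{proof}

Fix $\delta>0$ with $[a-\delta,a+\delta]\subset(0,b')$, and consider the compact set of those $\tau$ for which $|\mu(P_\tau)-a|\leq\delta$. On this set, $\mu(P_\tau)$ is a simple isolated eigenvalue. Its positive eigenfunction $\varphi_\tau$ of norm $1$ therefore depends continuously on $\tau$ in $H^1$, and hence in $\mathcal{C}^\infty$ on compact sets. We write $\mu(P_\tau)=s_\tau(1-s_\tau)$ with $1/2<s_\tau<1$.

\begin{lemma}
\label{lem:Ground}
The following hold uniformly for these values of $\tau$.
\begin{enumerate}
\item   In each cusp, $\varphi_\tau=c\,e^{(s_\tau-1)r}+O(e^{2r})$, and the gradient of the error is also $O(e^{2r})$.
\item   In the funnel, $\int_0^1\varphi_\tau\,d\theta=c\,u_{s_\tau}(r)$, and $\partial_r^j\partial_\theta^l\varphi_\tau=O(e^{-s_\tau r})$ for $j\leq2$ and $l\leq1$.
\end{enumerate}
The coefficient $c$ depends on the end. It is positive and continuous in $\tau$.
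\end{lemma}
\begin{proof}
In each end, the mean of $\varphi_\tau$ over $\theta$ is a positive, square integrable, radial solution. This gives the leading terms and the assertions about $c$. In a cusp, the remaining Fourier modes are given by $K$-Bessel functions, and their sum decays exponentially in $e^{-r}$. This proves (1).

For (2), increase $r_0$ so that $u_{s_\tau}>0$ on $\{r\geq r_0\}$. Suppose that $v\in H^1(\{r\geq r_0\})$ solves $\Delta v=\mu(P_\tau)v$ and that $|v|\leq Cu_{s_\tau}$ on $\{r=r_0\}$. The positive part $v_+$ of $\pm v-Cu_{s_\tau}$ vanishes on the boundary and satisfies $\|\nabla v_+\|^2=\mu(P_\tau)\|v_+\|^2$. Since the funnel lies in a hyperbolic cylinder, $v_+=0$. Thus $|v|\leq Cu_{s_\tau}$ throughout. Applying this to $\varphi_\tau$ and to its difference quotients in $\theta$ gives the bounds with $j=0$. Both $\varphi_\tau$ and $\partial_\theta\varphi_\tau$ solve the equation, so interior estimates on unit balls give the remaining bounds.
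\end{proof}


\section{Covers with large cusps}
\label{sec:Cover}

The goal of this section is Theorem~\ref{thrm:Cover}. It provides surfaces with a nearly optimal spectral gap and several large cusps, for which the resolvent between two different cusps can be computed.

\subsection{The thrice-punctured sphere}

Let $\Lambda$ be the image of $\Gamma_0(4)$ in $\operatorname{PSL}_2(\R)$. It is freely generated by $A\colon z\mapsto z+1$ and $B\colon z\mapsto z/(4z+1)$, and $X=\Lambda\backslash\HH$ is the thrice-punctured sphere. For $z=x+iy$ and $\gamma\notin\langle A\rangle$, we have $\im\gamma z\leq1/(16y)$. The constant term of the Eisenstein series at $\infty$ is given for $s>1$ by
\begin{equation}
\label{eq:Constant}
    \int_0^1\sum_{\substack{\gamma\in\langle A\rangle\backslash\Lambda\\ \gamma\neq1}}(\im\gamma z)^s\,dx=\Phi(s)\,y^{1-s},
\end{equation}
where, by \cite[Theorem 3.4]{iwaniec} and the Euler product,
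\[
    \Phi(s)=\sqrt\pi\,\frac{\Gamma(s-\frac12)}{\Gamma(s)}\sum_{\substack{c>0\\4\mid c}}\frac{\#(\Z/c\Z)^\times}{c^{2s}}
    =\sqrt\pi\,\frac{\Gamma(s-\frac12)}{\Gamma(s)}\,\frac{\zeta(2s-1)}{\zeta(2s)}\,\frac{2^{1-2s}}{2^{2s}-1}.
\]
The last expression is holomorphic for $\operatorname{Re}s>1/2$ and $s\neq1$. Since $\zeta<0$ on $(0,1)$,
\begin{equation}
\label{eq:Sign}
    \Phi(s)<0\qquad\text{for }1/2<s<1.
\end{equation}

\subsection{Random covers}

A homomorphism $\sigma$ from $\Lambda$ to the symmetric group on $[n]=\{1,\ldots,n\}$ determines a cover $Y_\sigma=\Lambda\backslash(\HH\times[n])$ of $X$. We choose $\sigma(A)$ and $\sigma(B)$ independently and uniformly. By Theorem~\ref{thrm:OR}, the spectrum of $X$ below $1/4$ consists of the simple eigenvalue $0$. The theorem of Hide and Magee therefore takes the following form.

\begin{theorem}[{\cite[Theorem 1.1]{HM}}]
\label{thrm:HM}
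For each $b'\in(0,1/4)$, the probability that $\NN(Y_\sigma,b')=1$ tends to $1$ as $n\to\infty$.
\end{theorem}

We also need an elementary law of large numbers. For $\xi\colon[n]\to\R$, we denote the mean of $\xi$ by $\bar\xi$.

\begin{lemma}
\label{lem:LLN}
Let $\gamma\in\Lambda\smallsetminus\langle A\rangle$, and for each $n$ let $\xi,\xi'\colon[n]\to[-1,1]$ depend only on $\sigma(A)$. Then
\[
    \frac1n\sum_{m\in[n]}\xi(m)\,\xi'\big(\sigma(\gamma)m\big)-\bar\xi\,\bar\xi'\longrightarrow0
    \qquad\text{in probability.}
\]
\end{lemma}
\begin{proof}
Write $\gamma=A^{k_d}B^{e_d}\cdots A^{k_1}B^{e_1}A^{k_0}$ as a reduced word, with $d\geq1$ and $e_j=\pm1$. Thus $k_j\neq0$ whenever $e_{j+1}=-e_j$. Condition on $\sigma(A)$, and choose $m_1,m_2\in[n]$ independently and uniformly. Apply the letters of $\gamma$ in turn to $m_1$ and then to $m_2$, revealing values of $\sigma(B)^{\pm1}$ only when they are needed. Call an application of $\sigma(B)^{\pm1}$ \emph{free} if the required value has not yet been revealed. The outcome of a free step is uniform on the complement of a set of at most $2d$ points.

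The first step for each $m_l$ is free with probability $1-O(1/n)$. Suppose that step $j<d$ is free and has outcome $m$. Step $j+1$ is applied to $\sigma(A)^{k_j}m$. It can fail to be free only if this point is among the $O(1)$ points met earlier, or if it equals $m$ and $e_{j+1}=-e_j$. In the second case, $k_j\neq0$ and $m$ is a fixed point of $\sigma(A)^{k_j}$. The expected number of such fixed points is at most $|k_j|$.

It follows that the conditional law of $(m_1,\sigma(\gamma)m_1,m_2,\sigma(\gamma)m_2)$ differs from the uniform law on $[n]^4$, in total variation, by a quantity whose expectation is $O(1/n)$. The same bound holds for the second moment of the expression in the lemma.
\end{proof}

\subsection{The resolvent between two cusps}

A cycle of $\sigma(A)$ of length $w$ determines a cusp of $Y_\sigma$ of \emph{width} $w$. Its part above $\{y>1/2\}$ is $(\R/w\Z)\times(1/2,\infty)$, and has the coordinates $r=\log(w/y)$ and $\theta=x/w$ of Equation~\eqref{eq:End}. Given such cusps with widths $w_1,\ldots,w_M$, we let $E_i$ be the band $\{\log w_i-1\leq r\leq\log w_i\}$ in the $i$th cusp. For $F\in L^2([-1,0]\times\R/\Z)$, we let $F^{(i)}$ be the function that equals $F(r-\log w_i,\theta)$ on $E_i$ and vanishes elsewhere, and we set
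\[
    \widehat F(s)=\int_0^1\!\!\int_{-1}^0F(t,\theta)\,e^{st}\,dt\,d\theta.
\]

\begin{theorem}
\label{thrm:Cover}
Let $0<b'<1/4$ and $M\geq1$. For all sufficiently large $n$ there is a connected cover $Y_n$ of $X$ of degree $n$ with $\NN(Y_n,b')=1$ and with $M$ distinguished cusps of widths $w_i\geq n/(4M)$, such that the following holds. If $i\neq j$, $1/2<s<1$, and $s(1-s)<b'$, then
\begin{equation}
\label{eq:Resolvent}
    \lim_{n\to\infty}\frac{n}{w_iw_j}\Big\langle F^{(i)},\big(\Delta-s(1-s)\big)^{-1}G^{(j)}\Big\rangle
    =\frac{\Phi(s)}{2s-1}\,\widehat F(s)\,\widehat G(s),
\end{equation}
uniformly for $F$ and $G$ in compact subsets of $L^2([-1,0]\times\R/\Z)$.
\end{theorem}
\begin{proof}
We first choose the covers. We then prove Equation~\eqref{eq:Resolvent} for $s>1$, where the resolvent is given by a convergent series, and finally continue it analytically using the spectral gap.

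List the cycles of $\sigma(A)$ in order of their least elements. Given the earlier cycles, the length of the next is uniformly distributed between $1$ and the number of points that remain. Hence, for large $n$, the first $M$ cycles all have lengths in $[n/(4M),n/(2M)]$ with probability at least $(5M)^{-M}$. On this event, we distinguish the corresponding cusps. Let $\omega$ be one of the functions $\cos2\pi l\theta$ and $\sin2\pi l\theta$, and let $m_i$ be the least element of the $i$th cycle. Define $\xi_{i,\omega}\colon[n]\to[-1,1]$ by $\xi_{i,\omega}(\sigma(A)^{-k}m_i)=\omega(k/w_i)$, and by $0$ off that cycle. Its mean is $(w_i/n)\int_0^1\omega+o(1)$.

There are only countably many choices of $\gamma\notin\langle A\rangle$ and of pairs of these functions. By Theorem~\ref{thrm:HM}, Lemma~\ref{lem:LLN}, and a diagonal argument, we can choose one $\sigma$ in our event for each large $n$ so that $Y_n=Y_\sigma$ has $\NN(Y_n,b')=1$, and so that the expression in Lemma~\ref{lem:LLN} tends to $0$ for every one of those choices. The cover $Y_n$ is connected because its eigenvalue $0$ is simple.

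Put $\lambda=s(1-s)$. We have $\|F^{(i)}\|^2\leq w_i\|F\|^2$. The bilinear forms on the left of Equation~\eqref{eq:Resolvent} are therefore bounded uniformly in $n$, and locally uniformly for $\lambda$ in the connected open set
\[
    \Omega=\C\smallsetminus\big(\{0\}\cup[b',\infty)\big).
\]
Hence it suffices to prove convergence for $F=p(t)\omega(\theta)$ and $G=p'(t)\omega'(\theta)$, where $p$ and $p'$ are continuous and $\omega$ and $\omega'$ are as above. We regard $p$ and $p'$ as functions of $y=e^{-t}$ on the rectangle $D=[0,1]\times[1,e]\subset\HH$, and we put $\hat p(s)=\int_1^ep\,y^{-1-s}\,dy$.

Let $s>1$, and let $k_s>0$ be the kernel of $(\Delta-\lambda)^{-1}$ on $\HH$. Up to an error of norm $o(\sqrt n)$, the function $F^{(i)}$ equals $\xi_{i,\omega}(m)p$ on each cell $D\times\{m\}$, and similarly for $G^{(j)}$. Consequently,
\[
    \big\langle F^{(i)},(\Delta-\lambda)^{-1}G^{(j)}\big\rangle
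    =\sum_{\gamma\in\Lambda}I(\gamma)\sum_{m\in[n]}\xi_{i,\omega}(m)\,\xi_{j,\omega'}\big(\sigma(\gamma)^{-1}m\big)+o(n),
\]
where $I(\gamma)$ is the integral of $k_s(z,\gamma z')p(z)p'(z')$ over $D\times D$. The sum $\sum|I(\gamma)|$ is finite, being at most $\langle|p|,(\Delta-\lambda)^{-1}|p'|\rangle$ computed on $X$. The terms with $\gamma\in\langle A\rangle$ vanish, because $\sigma(A)$ preserves the two cycles and $i\neq j$. By dominated convergence, the limit in Equation~\eqref{eq:Resolvent} exists and equals
\[
    \Big(\int_0^1\omega\Big)\Big(\int_0^1\omega'\Big)\sum_{\gamma\notin\langle A\rangle}I(\gamma).
\]

To evaluate the sum, we add over each coset $\gamma\langle A\rangle$, which unfolds the second copy of $D$ to the strip $\{1\leq y\leq e\}$. On functions of $y$ alone, $(\Delta-\lambda)^{-1}$ has the kernel $(2s-1)^{-1}\min(y,y')^s\max(y,y')^{1-s}$ with respect to $dy'/y'^2$. Thus, for $\im z\leq1$, the integral of $k_s(z,z')p'(z')$ over the strip is $(2s-1)^{-1}\hat p'(s)(\im z)^s$. This applies at $\gamma^{-1}z$ whenever $z\in D$ and $\gamma\notin\langle A\rangle$. Equation~\eqref{eq:Constant} now gives
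\[
    \sum_{\gamma\notin\langle A\rangle}I(\gamma)=\frac{\Phi(s)}{2s-1}\,\hat p(s)\,\hat p'(s),
\]
which proves Equation~\eqref{eq:Resolvent} for $s>1$, that is, for $\lambda<0$.

Both sides are holomorphic functions of $\lambda\in\Omega$, with $s=\frac12+\sqrt{\frac14-\lambda}$. By Vitali's theorem, the convergence extends to all of $\Omega$, and in particular to $0<\lambda<b'$.
\end{proof}


\section{Connected sums}
\label{sec:Sums}

We now attach the summands of Section~\ref{sec:Small} to the covers of Section~\ref{sec:Cover}, and we approximate the small eigenvalues of the result. Throughout, we fix numbers
\[
    0<a_1\leq\cdots\leq a_N<b<b'<1/4
\]
and integers $q_1,\ldots,q_\nu\geq2$, where $\nu\geq0$. We choose $\delta>0$ so that the intervals $[a-\delta,a+\delta]$, for the distinct values $a$ among the $a_i$, are disjoint and contained in $(0,b)$. We write $i\sim j$ if $i\neq j$ and $a_i=a_j$, and we let $m_i$ be the number of times that the value $a_i$ occurs.

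\subsection{The construction}
\label{subsec:Construction}

For $i\leq N$, let $(P_{i,\tau})$ be the family given by Proposition~\ref{prop:Small} for $a=a_i$ and $k=m_i-1$. We label its cusps by the indices $j\sim i$. Let $Y=Y_n$ be given by Theorem~\ref{thrm:Cover} with $M=N+\nu$, where $n$ is large and $n\equiv M\pmod2$. Since $\chi(Y)=-n$, the number of cusps of $Y$ is congruent to $n$ modulo $2$. We can therefore arrange the cusps of $Y$ that are not distinguished in pairs.

Write $a_i=s_i(1-s_i)$ with $1/2<s_i<1$, and set
\[
    \ve_i=n^{1/2-s_i},\qquad R=\log n.
\]
By continuity, for large $n$ there is an interval $[\tau_i^-,\tau_i^+]$ on which
\begin{equation}
\label{eq:Tune}
    |\mu(P_{i,\tau})-a_i|\leq\ve_i^{3/2},
    \qquad\text{with}\quad
    \mu(P_{i,\tau_i^\pm})=a_i\pm\ve_i^{3/2}.
\end{equation}
Let $L>1$ be a constant, to be chosen in Section~\ref{sec:Prescribe}. Our parameters are
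\[
    \tau_i\in[\tau_i^-,\tau_i^+]\quad(i\leq N)
    \qquad\text{and}\qquad
    \ell_{ij}=\ell_{ji}\in\Big[\frac{1}{Ln},\frac{L}{n}\Big]\quad(i\sim j).
\]
They range over a closed box $\PP_n$. From now on, the symbols $O$ and $o$ refer to $n\to\infty$. They are uniform on $\PP_n$, but may depend on $L$.

Given a point of $\PP_n$, set $P_i=P_{i,\tau_i}$ for $i\leq N$ and $P_{N+k}=D_{q_k}$ for $k\leq\nu$. Each $P_i$ has one end on which $r\to+\infty$, with metric $h_{\kappa_i}$ and $\kappa_i=O(1)$. Fix a smooth function $\beta\colon\R\to[0,1]$ that equals $1$ near $(-\infty,0]$ and $0$ near $[1,\infty)$. We perform the following gluings, respecting orientations.
\begin{enumerate}
\item   For each $i\leq M$, delete $\{r>R/2+1\}$ from this end of $P_i$ and $\{r<R/2\}$ from the $i$th distinguished cusp of $Y$. Identify the two annuli $\{R/2\leq r\leq R/2+1\}$ by their coordinates. Give the common annulus the metric of Equation~\eqref{eq:End} with $\kappa$ replaced by $\kappa_i\beta(r-R/2)$.
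\item   For each pair $i\sim j$, delete $\{r<-R/2\}$ from the cusp of $P_i$ labeled $j$ and from the cusp of $P_j$ labeled $i$. Insert the part $\{r\leq-R/2\}$ of $C_\ell$, where $\ell=\ell_{ij}$. On its two outermost annuli $\{-R/2-1\leq r\leq-R/2\}$, replace $\kappa=\ell^2/4$ by $\kappa\beta(r+R/2+1)$.
\item   Join each remaining pair of cusps of $Y$ as in (2), with $\ell=1/n$.
\end{enumerate}
Step (1) takes the connected sum of $Y$, with its distinguished punctures filled in, with the compactifications of the $P_i$. Steps (2) and (3) add handles, which we call \emph{necks}. The result is a closed connected orbisurface $S$ with cone points of orders $q_1,\ldots,q_\nu$. Its genus $g$ satisfies
\begin{equation}
\label{eq:Genus}
    2g-2=n+\sum_{i\leq N}m_i-\nu.
\end{equation}

On every annulus where we interpolated, $\kappa e^{-2r}=O(1/n)$. The curvature is therefore $-1+O(1/n)$. We give $S$ the hyperbolic metric provided by Lemma~\ref{lem:Uniformize}. The coordinates identify each of the following sets with an open subset of $S$:
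\begin{itemize}
\item   the part $U_i$ of $P_i$ where $r>-R/2-1$ in the cusps and $r<\log w_i+1/2$ in the remaining end;
\item   the part $U_Y$ of $Y$ where $r>R/2-1$ in the distinguished cusps and $r>-R/2-1$ in the others;
\item   for each neck, the part $\{r<0\}$ of its cylinder $C_\ell$.
\end{itemize}
These sets cover $S$. On each of them, the metric of $S$ is $O(1/n)$-close to the metric of $P_i$, $Y$, or $C_\ell$, respectively.

\begin{proposition}
\label{prop:Count}
For large $n$, we have $\NN(S,b)\leq N+1$ throughout $\PP_n$.
\end{proposition}
\begin{proof}
The sets above overlap only in pairs, along disjoint annuli on which $r$ ranges over an interval of length at least $R/3$. Hence there is a subordinate partition as in Lemma~\ref{lem:Localize} with gradients $O(1/R)$. We have $\NN(Y,b')=1$ and $\NN(P_i,b')\leq1$ for $i\leq N$, while the cones and cylinders contribute nothing.
\end{proof}

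\subsection{Approximate eigenfunctions}
\label{subsec:Quasi}

Fix one of the values $a=s(1-s)$ in our sequence. Let $I=\{i\mid a_i=a\}$ and $\ve=n^{1/2-s}$, and define $Q$ and $\|\cdot\|_*$ on $S$ by Equation~\eqref{eq:Q}. Since $s<1$,
\begin{equation}
\label{eq:Negligible}
    1/n=o(\ve^2).
\end{equation}
The interactions that we wish to compute have order $\ve^2$, so the differences between the various metrics will be negligible.

For $i\in I$, let $\mu_i=\mu(P_i)$ and let $\varphi_i$ be the positive eigenfunction of $P_i$ of norm $1$. We denote its coefficients in Lemma~\ref{lem:Ground} by $c_i$ in the funnel and by $c_{ij}$ in the cusp labeled $j$. They lie between positive constants that do not depend on $n$ or $L$. By Equation~\eqref{eq:Tune}, the exponent in that lemma is $s+O(\ve^{3/2})$. Replacing it by $s$ in the region $|r|\leq2R$ therefore causes a relative error $O(\ve^{3/2}R)$.

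Recall the band $E_i$ from Section~\ref{sec:Cover}, which lies in $U_i\cap U_Y$. Let $E_{ij}$ be the band $\{-R/2\leq r\leq-R/2+1\}$ in the cusp of $P_i$ labeled $j$. We use three kinds of cutoff functions.
\begin{itemize}
\item   The function $\beta_i$ equals $\beta(r-\log w_i+1)$ on $E_i$ and $1-\beta(r+R/2)$ on each $E_{ij}$. It equals $1$ on the part of $U_i$ enclosed by these bands and $0$ elsewhere.
\item   The function $\beta_{ij}$ equals $\beta(r+R/2)$ on both halves of the neck that joins $P_i$ to $P_j$, and $0$ elsewhere. Thus $\beta_i+\beta_{ij}=1$ on $E_{ij}$.
\item   The function $\chi$ is supported in $U_Y$. As $r$ increases, it rises from $0$ to $1$ on $[R/2,3R/4]$ in the distinguished cusps and on $[-R/2,-R/4]$ in the others, with $\chi'$ and $\chi''$ of size $O(1/R)$. It equals $1$ on the rest of $U_Y$, and in particular on each $E_i$.
\end{itemize}

Let $f_i$ be the function on $Y$ that equals $[\Delta,\beta_i]\varphi_i$ on $E_i$ and vanishes elsewhere, and set
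\[
    v_i=-(\Delta_Y-a)^{-1}f_i.
\]
The band $E_i$ has area $O(n)$, and $f_i=O(n^{-s})$ by Lemma~\ref{lem:Ground}. Since $\NN(Y,b')=1$, we obtain
\begin{equation}
\label{eq:HubNorm}
    \|f_i\|=O(\ve)\quad\text{and}\quad\|v_i\|_{H^1}=O(\ve).
\end{equation}

On the neck joining $P_i$ to $P_j$, let $\Psi_{ij}$ be $c_{ij}$ times the function of Lemma~\ref{lem:Neck}, with the side $\rho<0$ facing $P_i$. On the bands $E_{ij}$ and $E_{ji}$, we have $e^r\asymp n^{-1/2}$ and $\kappa e^{-2r}=O(1/n)$. The functions $e^{(s-1)r}$ and $\ell_{ij}^{2s-1}e^{-sr}$ then have $H^1$ norms $O(\ve^{1/2})$ and $O(\ve^{3/2})$ on these bands. By Lemmas~\ref{lem:Neck} and \ref{lem:Ground}, with errors measured in the $H^1$ norm of the band,
\begin{equation}
\label{eq:NeckNorm}
\begin{aligned}
    \varphi_i&=c_{ij}e^{(s-1)r}+O(\ve^{3/2})&&\text{on }E_{ij},\\
    \Psi_{ij}&=c_{ij}e^{(s-1)r}+O(\ve^{3/2})&&\text{on }E_{ij},\\
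    \Psi_{ij}&=c_{ij}T\ell_{ij}^{2s-1}e^{-sr}+O(\ve^{3/2}/n)&&\text{on }E_{ji}.
\end{aligned}
\end{equation}
On the whole neck, $\Psi_{ij}$ and its gradient are $O\big((\ell_{ij}e^{|\rho|})^{s-1}\big)$, so $\|\beta_{ij}\Psi_{ij}\|_{H^1}=O(\ve^{1/2})$.

Our approximate eigenfunctions are
\[
    \psi_i=\beta_i\varphi_i+\chi v_i+\sum_{j\sim i}\beta_{ij}\Psi_{ij},\qquad i\in I.
\]

\begin{lemma}
\label{lem:Quasi}
For $i,j\in I$, we have $\langle\psi_i,\psi_j\rangle=\delta_{ij}+o(1)$ and $\|\psi_i\|_*=o(\ve)$.
\end{lemma}
\begin{proof}
The functions $\beta_i\varphi_i$ have disjoint supports, and their norms tend to $1$ by Lemma~\ref{lem:Ground}. The other terms of $\psi_i$ have norm $O(\ve^{1/2})$. This proves the first claim.

Each term of $\psi_i$ has $H^1$ norm $O(1)$ and is supported in one of the open sets listed in Section~\ref{subsec:Construction}. We may therefore replace the metric of $S$ by the model metric, integrate by parts, and change the metric back. For all $u\in H^1(S)$, and up to errors $O(1/n)\|u\|_{H^1}$, this gives
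\begin{align}
    Q(\beta_i\varphi_i,u)&=\Big\langle(\mu_i-a)\beta_i\varphi_i+f_i-\sum_{j\sim i}\mathbf{1}_{E_{ij}}[\Delta,\beta_{ij}]\varphi_i,\,u\Big\rangle,\label{eq:One}\\
    Q(\chi v_i,u)&=\big\langle-f_i+[\Delta,\chi]v_i,\,u\big\rangle,\label{eq:Two}\\
    Q(\beta_{ij}\Psi_{ij},u)&=\big\langle[\Delta,\beta_{ij}]\Psi_{ij},\,u\big\rangle.\label{eq:Three}
\end{align}
Adding these, we find
\begin{equation}
\label{eq:Residual}
    Q(\psi_i,u)=\Big\langle(\mu_i-a)\beta_i\varphi_i+[\Delta,\chi]v_i+\sum_{j\sim i}(d_{ij}+d'_{ij}),\,u\Big\rangle+O(1/n)\|u\|_{H^1},
\end{equation}
where
\[
    d_{ij}=\mathbf{1}_{E_{ij}}[\Delta,\beta_{ij}](\Psi_{ij}-\varphi_i)
    \quad\text{and}\quad
    d'_{ij}=\mathbf{1}_{E_{ji}}[\Delta,\beta_{ij}]\Psi_{ij}.
\]
By Equations~\eqref{eq:Tune} and \eqref{eq:NeckNorm}, the functions $(\mu_i-a)\beta_i\varphi_i$, $d_{ij}$, and $d'_{ij}$ have norm $O(\ve^{3/2})$. By Equation~\eqref{eq:HubNorm}, the function $[\Delta,\chi]v_i$ has norm $O(\ve/R)$. The second claim follows.
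\end{proof}

\subsection{The interaction between summands}

The next result displays the two interactions of opposite sign.

\begin{proposition}
\label{prop:Interaction}
For $i\in I$,
\begin{equation}
\label{eq:Diagonal}
    Q(\psi_i,\psi_i)=(\mu_i-a)\big(1+o(1)\big)+O(\ve^2).
\end{equation}
For distinct $i,j\in I$,
\begin{equation}
\label{eq:OffDiagonal}
    \frac{Q(\psi_i,\psi_j)}{(2s-1)\ve^2}
    =|\Phi(s)|\,c_ic_j\Big(\frac{w_iw_j}{n^2}\Big)^{1-s}-T\,c_{ij}c_{ji}\,(n\ell_{ij})^{2s-1}+o(1).
\end{equation}
\end{proposition}
\begin{proof}
We put $u=\psi_j$ in Equation~\eqref{eq:Residual} and treat the three terms in turn. The errors $O(1/n)$ are negligible by Equation~\eqref{eq:Negligible}.

If $i=j$, the first term contributes $(\mu_i-a)(1+o(1))$. If $i\neq j$, then $\psi_j$ has norm $O(\ve)$ on the support of $\beta_i$, so this term contributes $O(\ve^{5/2})$.

The second term is supported in $U_Y$, where $\psi_j=\beta_j\varphi_j+\chi v_j$. Its pairing with $\chi v_j$ is $O(\ve^2/R)$. For the other pairing, we compute $Q(\chi v_i,\beta_j\varphi_j)$ in two ways, by Equation~\eqref{eq:Two} and by Equation~\eqref{eq:One}. As $(\mu_j-a)\langle\beta_j\varphi_j,\chi v_i\rangle=O(\ve^{5/2})$, the result is
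\[
    \big\langle[\Delta,\chi]v_i,\psi_j\big\rangle=\langle f_j,v_i\rangle+\langle f_i,\beta_j\varphi_j\rangle+o(\ve^2).
\]
When $i=j$, the right side is $O(\ve^2)$. Suppose that $i\neq j$, so that $\langle f_i,\beta_j\varphi_j\rangle=0$. Write $f_i=w_i^{-s}F_i^{(i)}$. By Lemma~\ref{lem:Ground}(2), the functions $F_i$ are uniformly bounded and uniformly Lipschitz on $[-1,0]\times\R/\Z$, so they lie in a fixed compact subset of $L^2$. By the same lemma, the mean of $F_i$ over $\theta$ is $c_i[\Delta,\beta(t+1)]e^{-st}+o(1)$. Equation~\eqref{eq:Wronskian} then gives $\widehat F_i(s)=-(2s-1)c_i+o(1)$. By Theorem~\ref{thrm:Cover},
\[
    \langle f_j,v_i\rangle=-\big\langle f_j,(\Delta_Y-a)^{-1}f_i\big\rangle
    =-(2s-1)\Phi(s)\,c_ic_j\frac{(w_iw_j)^{1-s}}{n}+o(\ve^2).
\]
In view of Equation~\eqref{eq:Sign} and $\ve^2=n^{1-2s}$, this is the first term of Equation~\eqref{eq:OffDiagonal}.

It remains to consider the necks. On the bands $E_{ik}$ and $E_{ki}$, the function $\psi_i$ has norm $O(\ve^{1/2})$. The necks therefore contribute $O(\ve^2)$ when $i=j$, which completes the proof of Equation~\eqref{eq:Diagonal}. When $i\neq j$, the function $\psi_j$ vanishes on these bands unless $k=j$. By Equation~\eqref{eq:NeckNorm}, with errors in $L^2$, it is $O(\ve^{3/2})$ on $E_{ij}$ and equals $c_{ji}e^{(s-1)r}+O(\ve^{3/2})$ on $E_{ji}$. Hence $\langle d_{ij},\psi_j\rangle=O(\ve^3)$, and Equation~\eqref{eq:Wronskian} gives
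\[
    \langle d'_{ij},\psi_j\rangle=-(2s-1)\,T\,c_{ij}c_{ji}\,\ell_{ij}^{2s-1}+o(\ve^2).
\]
Since $\ell_{ij}^{2s-1}=(n\ell_{ij})^{2s-1}\ve^2$, this is the second term of Equation~\eqref{eq:OffDiagonal}.
\end{proof}


\section{Prescribing a finite part of the spectrum}
\label{sec:Prescribe}

We now use the parameters of Section~\ref{sec:Sums} to make the approximation exact. Colin de Verdi\`ere's stability argument \cite{CdV88} takes a simple form here, because each entry of the interaction matrix has its own parameter. We need only the Poincar\'e--Miranda theorem \cite{kulpa}: a continuous map from a closed box in $\R^d$ to $\R^d$ has a zero if, for each $k$, its $k$th component has opposite signs on the two faces perpendicular to the $k$th axis.

\begin{theorem}
\label{thrm:Main}
Let $0<a_1\leq\cdots\leq a_N<b<1/4$ be real numbers, and let $q_1,\ldots,q_\nu\geq2$ be integers, where $\nu\geq0$. For every sufficiently large $g$, there is a closed connected hyperbolic orbisurface $S$ of genus $g$, with exactly $\nu$ cone points of orders $q_1,\ldots,q_\nu$, such that
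\[
    \lambda_k(S)=a_k\quad\text{for }1\leq k\leq N,
    \qquad\text{and}\qquad
    \lambda_{N+1}(S)>b.
\]
In particular, taking $\nu=0$, there is a closed hyperbolic surface of genus $g$ with these eigenvalues.
\end{theorem}
\begin{proof}
Choose $b'\in(b,1/4)$ and define $n$ by Equation~\eqref{eq:Genus}. The sum $\sum m_i$ is the sum of the squares of the multiplicities, so it is congruent to $N$ modulo $2$. Hence $n\equiv N+\nu\pmod2$, and for large $g$ the construction of Section~\ref{subsec:Construction} applies.

The first term on the right of Equation~\eqref{eq:OffDiagonal}, and the coefficient $Tc_{ij}c_{ji}$ of the second, lie between positive constants that do not depend on $n$ or $L$. We may therefore fix $L$ so large that the difference of the two terms is bounded below by a positive constant when $n\ell_{ij}=1/L$, and is at most $-1$ when $n\ell_{ij}=L$. We then take $n$ large.

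For each distinct value $a$, with index set $I$, let $\Pi_a$ be the spectral projection of $S$ for $(a-\delta/2,a+\delta/2)$. By Lemmas~\ref{lem:Project} and \ref{lem:Quasi}, the functions $\Pi_a\psi_i$ with $i\in I$ are linearly independent, so $\Pi_a$ has rank at least $|I|$. Together with $\lambda_0=0$, this accounts for $N+1$ eigenvalues in $[0,b]$. By Proposition~\ref{prop:Count} there are no others. Thus, throughout $\PP_n$, we have $\lambda_{N+1}(S)>b$, and the $\Pi_a\psi_i$ form a basis of the range of $\Pi_a$.

The orbisurfaces $S$, for points of $\PP_n$, can be identified with a single orbifold by reparametrizing the middle of each neck. The metrics then vary continuously by Lemma~\ref{lem:Uniformize}, and the $\psi_i$ vary continuously in $H^1$. The projections $\Pi_a$ are continuous as well, because $a\pm\delta/2$ is never an eigenvalue. Hence
\[
    H_{ij}=Q(\Pi_a\psi_i,\Pi_a\psi_j),\qquad i,j\in I,
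\]
are continuous functions on $\PP_n$. By Lemmas~\ref{lem:Project} and \ref{lem:Quasi},
\[
    H_{ij}=Q(\psi_i,\psi_j)+o(\ve^2).
\]

By Equations~\eqref{eq:Tune} and \eqref{eq:Diagonal}, the function $H_{ii}$ is negative on the face $\tau_i=\tau_i^-$ and positive on the face $\tau_i=\tau_i^+$. By Equation~\eqref{eq:OffDiagonal} and our choice of $L$, for $i\sim j$ the function $H_{ij}$ is positive on the face $\ell_{ij}=1/(Ln)$ and negative on the face $\ell_{ij}=L/n$. As $a$ ranges over the distinct values, we obtain exactly one function for each coordinate of $\PP_n$. The Poincar\'e--Miranda theorem gives a point at which all of them vanish.

At this point, for each $a$, the form $\langle\nabla u,\nabla v\rangle-a\langle u,v\rangle$ vanishes identically on the range of $\Pi_a$. All $|I|$ eigenvalues in $(a-\delta/2,a+\delta/2)$ are therefore equal to $a$, which completes the proof.
\end{proof}

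\begin{remark}
The full spectrum of a closed hyperbolic orbisurface determines the number of cone points of each order \cite{DS}. Theorem~\ref{thrm:Main} shows that, for any $b<1/4$, the spectrum in $[0,b]$ does not determine them even when the genus is known. Indeed, a surface and a singular orbisurface of the same genus can have any common prescribed spectrum in $(0,b]$.
\end{remark}

For the last two results, we recall Cheng's estimate \cite{cheng}: a closed hyperbolic surface of diameter $d$ has $\lambda_k\leq1/4+Ck^2/d^2$, where $C$ is a universal constant. The diameter tends to infinity with the genus, since the area does.

\begin{theorem}
\label{thrm:Limit}
For each $N\geq1$, the limit points of $\big(\lambda_1(S),\ldots,\lambda_N(S)\big)$, along sequences of closed hyperbolic surfaces whose genus tends to infinity, form exactly the simplex $\{0\leq a_1\leq\cdots\leq a_N\leq1/4\}$.
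\end{theorem}
\begin{proof}
Cheng's estimate shows that every limit point lies in the simplex. By Theorem~\ref{thrm:Main}, every point of the simplex with $a_1>0$ and $a_N<1/4$ is a limit point. These points are dense in the simplex, and the set of limit points is closed.
\end{proof}

\begin{theorem}
\label{thrm:Sharp}
For each $a>1/4$, there is an $N$ such that no closed hyperbolic surface has $\lambda_1=\cdots=\lambda_N=a$. Hence the constant $1/4$ in Theorem~\ref{thrm:Main} cannot be increased.
\end{theorem}
\begin{proof}
By Cheng's estimate, the condition $\lambda_1=a$ bounds the genus $g$ in terms of $a$. By a theorem of Besson \cite{besson}, the multiplicity of $\lambda_1$ is at most $4g+3$.
\end{proof}


\end{document}
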